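\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\def\RR{{\mathbb R}}
\def\OO{{\mathcal O}}
\begin{document}

\title{Black Holes, Harmonic Forms,\\ and Kerr--(Anti-)de Sitter Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Carter proved in 1971 that a Kerr black hole can only be deformed, through
stationary axisymmetric vacuum solutions, into other Kerr black holes. We prove the
corresponding theorem for a cosmological constant $\Lambda$ of either sign, and for all
subextremal values of the mass and spin. It follows from a non-perturbative
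result: when $\Lambda>0$, a stationary axisymmetric vacuum exterior with any number of horizons is
Kerr--de Sitter or Nariai as soon as the speciality index $\mathscr S$ of its Weyl curvature satisfies
$|\mathscr S-1|<1$. A similar statement holds when $\Lambda<0$. The proof carries
a Weitzenb\"ock technique of LeBrun over to Lorentzian signature, where the
eigenvalues of $W^+$ are complex, but where an exact identity restores the maximum principle.
\end{abstract}

\section{Introduction}

A Lorentzian $4$-manifold $(M,g)$ is called a {\em vacuum spacetime}, with cosmological constant $\Lambda$, if
$$\Ric=\Lambda g .$$
When $\Lambda=0$, rotating black holes in equilibrium are very rigid. The first theorem to this effect was
Carter's {\em no-hair theorem} \cite{car71}, which says that a family of stationary axisymmetric black holes
containing one Kerr metric contains nothing but Kerr metrics. Robinson \cite{rob} later upgraded this to outright
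uniqueness. Both arguments use the fact that the area of the symmetry orbits is a harmonic function on the
orbit space, and so can serve as a coordinate.

This fails when $\Lambda\neq0$, which is the case that concerns us here. Let us
normalize $\Lambda=3\kappa$, where $\kappa=\pm1$. The model solutions are then the
{\em Kerr--de Sitter} and {\em Kerr--anti-de Sitter} metrics \cite{car68}
\begin{equation}\label{kerr}
(r^2+p^2)\Big(\frac{dr^2}{Q}+\frac{dp^2}{P}\Big)
+\frac{P\,(d\tau+r^2d\psi)^2-Q\,(d\tau-p^2d\psi)^2}{r^2+p^2},
\end{equation}
where $|p|\leq a$ and
$$Q=(r^2+a^2)(1-\kappa r^2)-2mr,\qquad P=(a^2-p^2)(1+\kappa p^2).$$
When $a=0$, this is to be read as the Schwarzschild--(anti-)de Sitter metric. We always assume that the parameters are
{\em subextremal}: $m>0$, $1+\kappa a^2>0$, and $Q$ has a zero $r_+>0$ with $Q'(r_+)>0$.
The {\em exterior} is the region $r>r_+$ if $\kappa=-1$. If $\kappa=1$, it is the region between $r_+$ and the next zero $r_c$ of $Q$,
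and letting $r_c-r_+\to0$ produces the (possibly rotating) {\em Nariai} exteriors \cite{bm}.

Does Carter's theorem hold for these metrics, or do new stationary axisymmetric black holes branch off from them as the spin increases?
Kodama \cite{kod} treated the linearized question near the static limit, and Hintz \cite{hintz} proved local uniqueness,
without assuming axisymmetry, for slowly rotating Kerr--de Sitter. At large spin there are results on the
linear Teukolsky equation \cite{ct,gh}, and a stability theorem for $\Lambda>0$ that is conditional on mode stability \cite{hpv}.
There is also a local characterization of \eqref{kerr} and its relatives by an exact algebraic alignment condition \cite{ms}.
However, we know of no earlier nonlinear no-hair theorem for $\Lambda\neq0$ that covers all spins. Our objective is to prove one.

We work with the usual boundary conditions. A {\em stationary axisymmetric exterior}
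will mean a smooth, oriented and time-oriented vacuum spacetime, with commuting Killing fields $T$ and $\Phi$, and with a
connected, simply connected spacelike hypersurface $\Sigma$ with non-empty compact boundary, such that the following hold.
\begin{enumerate}
\item[(i)] $\Phi$ is tangent to $\Sigma$, is hypersurface-orthogonal within $\Sigma$, and generates an effective circle action of period $2\pi$
on $\Sigma$. Its zero set is called the {\em axis}.
\item[(ii)] Along $\Sigma$ we have $T=V\nu+\Omega\Phi$, where $\nu$ is the unit normal, $V$ and $\Omega$ are smooth, and $V>0$ on the interior of $\Sigma$.
\item[(iii)] Each component of $\partial\Sigma$, called a {\em horizon}, is a bifurcation surface; that is, some constant combination $T-\Omega_H\Phi$ vanishes on it.
\item[(iv)] If $\kappa=1$, then $\Sigma$ is compact. If $\kappa=-1$, then $\Sigma$ becomes compact upon adding one sphere at infinity, near which
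$$g=x^{-2}(dx^2+\gamma_x),\qquad \gamma_0=-dt^2+d\theta^2+\sin^2\theta\,d\phi^2 .$$
Here $\gamma_x$ is a family of metrics on $\RR\times S^2$, smooth up to $x=0$, while $T=\partial_t$, $\Phi=\partial_\phi$, and $\Sigma=\{t=0\}$.
\end{enumerate}
Conditions (i) and (ii) say that, on the region swept out from the interior of $\Sigma$ by the flow of $T$, the metric takes Carter's circular form
\begin{equation}\label{circ}
g=g_\OO+R^2(d\phi-\Omega\,dt)^2-V^2dt^2 ,
\end{equation}
where $g_\OO$ is a Riemannian metric on the $2$-dimensional space $\OO$ of principal orbits. Our classification statements refer to this region.
The orbits have area density $\rho=VR$, and their mean curvature vector has length $|d\log\rho|$.
When $\kappa=-1$, we extend $x$ to a positive invariant function on $\Sigma$.

Our hypotheses will be phrased in terms of the self-dual Weyl curvature $W^+$. In Lorentzian signature, the self-dual $2$-forms
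make up a {\em complex} vector bundle $\Lambda^+$ of rank $3$, and $W^+$ is a complex symmetric trace-free endomorphism of it.
The ratios of its eigenvalues are recorded by the {\em speciality index} \cite{bc}
$$\mathscr S=\frac{6\,[\tr (W^+)^3]^2}{[\tr (W^+)^2]^3}.$$
For the metrics \eqref{kerr}, the eigenvalues are $(2w,-w,-w)$, where $w=m(r\pm ip)^{-3}$, and so $\mathscr S\equiv1$. We will merely require that
$|\mathscr S-1|<1$, or more precisely that
\begin{equation}\label{disc}
\Big|\,[\tr (W^+)^2]^3-6\,[\tr (W^+)^3]^2\Big|<\big|\tr (W^+)^2\big|^3 .
\end{equation}
When $\kappa=-1$, the tensor $x^{-3}W^+$ extends smoothly to $x=0$, and we say that \eqref{disc} holds {\em at infinity} if it holds for this extension.

The motivation for \eqref{disc} is Riemannian. LeBrun \cite{leb15,leb19} showed that a compact Einstein $4$-manifold is conformally K\"ahler
if $W^+(\omega,\omega)>0$ for some self-dual harmonic $2$-form $\omega$. His method is to rescale the metric so that $\omega$ has constant length,
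contract a conformally weighted Weitzenb\"ock formula for $W^+$ with $\omega\otimes\omega$, and then control what happens where the rescaling degenerates.
Wu \cite{wu} and LeBrun \cite{leb21} reached the same conclusion, up to a double cover, when $\det W^+>0$, and Catino and Dameno \cite{cd} did so when the top eigenvalue is simple.
For Riemannian metrics with $T^2$ symmetry, Li and Sun \cite{ls} replaced such hypotheses by topological ones; see also \cite{chd}.
All of these arguments use the ordering of real eigenvalues, which is unavailable for a rotating black hole.
For a real symmetric $W^+$, however, \eqref{disc} says exactly that $\det W^+\neq0$, so it may be regarded as a complex version of Wu's condition.
We will show that it is just as effective.

\begin{main}\label{A}
A stationary axisymmetric exterior with $\Lambda>0$, and with any number of horizons, satisfies \eqref{disc} at every point of $\Sigma$
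if and only if it is a Kerr--de Sitter or Nariai exterior.
\end{main}

\begin{main}\label{B}
Consider a stationary axisymmetric exterior with $\Lambda=-3$, and with any number of horizons. Suppose that \eqref{disc} holds on $\Sigma$ and at infinity,
and that $|d\log\rho|\geq2$ on $\OO$. Then it is a Kerr--anti-de Sitter exterior. Conversely, every Kerr--anti-de Sitter exterior has these properties.
\end{main}

Now fix $\Sigma$ and its circle action, and topologize the set of exteriors by $C^\infty$ convergence of the induced metric $g_\Sigma$ and the functions
$V$ and $\Omega$. When $\kappa=-1$, use instead $x^2g_\Sigma$, $xV$, and $\Omega$ on the compactification of $\Sigma$. The no-hair theorem then holds with no curvature hypothesis at all.

\begin{main}\label{C}
The Kerr--de Sitter and Nariai exteriors form an open and closed subset of the space of stationary axisymmetric exteriors with $\Lambda=3$.
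The same is true of the Kerr--anti-de Sitter exteriors when $\Lambda=-3$. Thus, a continuous family of exteriors that contains one of these
solutions consists entirely of them.
\end{main}

We emphasize that we do not prove the full analogue of Robinson's theorem. A single rotating black hole lying in some other
component of the space of solutions is not ruled out, although Theorems \ref{A} and \ref{B} quantify how different it would have to be from \eqref{kerr}.

The main new ingredient is the identity proved in \S\ref{formula}. It is combined with the maximum principle in \S\ref{maximum}, the resulting metrics are identified in
\S\ref{typeD}, and the three theorems are deduced in \S\ref{proofs}.

\section{A Nonlinear Weitzenb\"ock Formula}\label{formula}

The calculations in this section are local, and apply to any vacuum metric of the form \eqref{circ}. Let $e^1,e^2$ be an orthonormal coframe for $g_\OO$, and set
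$e^3=R(d\phi-\Omega\,dt)$ and $e^4=iV\,dt$, so that $g=\sum e^a\otimes e^a$. We define the Hodge star using the volume form $e^{1234}$, and
extend the inner product {\em complex-bilinearly}, writing $\alpha^2=\alpha\cdot\alpha$ for a complex $1$-form $\alpha$.
The algebra is then formally the same as in the Riemannian case. In particular, $\Lambda^+$ is spanned by
$$\omega_0=e^{12}+e^{34},\qquad\omega_1=e^{13}+e^{42},\qquad\omega_2=e^{14}+e^{23}.$$

The isometry $(t,\phi)\mapsto(-t,-\phi)$ preserves $\omega_0$, but reverses $\omega_1$ and $\omega_2$. Hence $\omega_0$ is an eigenvector of $W^+$.
We call its eigenvalue $-w$, and, where $w\neq0$, we write the three eigenvalues as
$$\lambda_0=-w,\qquad\lambda_1=\tfrac12(1+3\sigma)w,\qquad\lambda_2=\tfrac12(1-3\sigma)w .$$
Thus $w$ and $\sigma^2$ are smooth complex-valued functions of the orbit. For the rest of this section, assume that $w\neq0$ and $\sigma\neq0$.
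A complex rotation of $(\omega_1,\omega_2)$ then diagonalizes $W^+$. This rotation can be realized by rotating $(e^1,e^2)$ and boosting $(e^3,e^4)$.
We may therefore assume that $W^+\omega_i=\lambda_i\omega_i$, while keeping the coframe invariant under $T$ and $\Phi$, with $e^1,e^2,e^3$ real and $e^4$ imaginary.

Let $(i,j,k)$ denote any cyclic permutation of $(0,1,2)$. Define endomorphisms $J_i$ of the $1$-forms, and $1$-forms $\alpha_i$ and $u_i$, by
$$\alpha\wedge\omega_i=\star J_i\alpha,\qquad\nabla\omega_i=\alpha_j\otimes\omega_k-\alpha_k\otimes\omega_j,\qquad u_i=J_i\alpha_i .$$
The following equations are essentially those of Derdzi\'nski \cite{derd}.

\begin{lem}\label{frame}
With these conventions,
\begin{align}
d\omega_i&=-(u_j+u_k)\wedge\omega_i,\label{f1}\\
d\lambda_i&=(\lambda_i-\lambda_j)u_k+(\lambda_i-\lambda_k)u_j,\label{f2}\\
\dv_g u_i&=2(\kappa+\lambda_i)+u_j\cdot u_k-u_i\cdot(u_j+u_k).\label{f3}
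\end{align}
\end{lem}
\begin{proof}
The $J_i$ are skew, and satisfy $J_i^2=-1$ and $J_iJ_j=-J_jJ_i=-J_k$. Hence
\begin{equation}\label{quat}
\alpha_j\wedge\omega_k=-u_j\wedge\omega_i,\quad\alpha_k\wedge\omega_j=u_k\wedge\omega_i,\quad
\alpha_j\wedge\alpha_k\wedge\omega_i=(u_j\cdot u_k)\,e^{1234},
\end{equation}
which gives \eqref{f1}. Since $g$ is Einstein, the curvature of $\Lambda^+$ is given by
\begin{equation}\label{curv}
d\alpha_i-\alpha_j\wedge\alpha_k=(\kappa+\lambda_i)\,\omega_i .
\end{equation}
Differentiating this yields
$$d\lambda_i\wedge\omega_i+(\kappa+\lambda_i)\,d\omega_i=(\kappa+\lambda_k)\,\alpha_j\wedge\omega_k-(\kappa+\lambda_j)\,\alpha_k\wedge\omega_j ,$$
and \eqref{f2} follows from \eqref{f1} and \eqref{quat}. Finally, $\star u_i=\alpha_i\wedge\omega_i$, so that
$d\star u_i=d\alpha_i\wedge\omega_i-\alpha_i\wedge d\omega_i$. Inserting \eqref{curv}, \eqref{quat}, and \eqref{f1} gives \eqref{f3}.
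\end{proof}

The reflection $(t,\phi)\mapsto(-t,-\phi)$ shows that $\alpha_0$ is a combination of $e^1,e^2$, while $\alpha_1$ and $\alpha_2$ are combinations of $e^3,e^4$.
All three $u_i$ are therefore $1$-forms on $\OO$. From now on, $\dv$ and $\Delta=\dv\circ\,d$ will refer to $g_\OO$. Set
$$h=d\log\rho,\qquad n=u_1-u_2,\qquad v=2u_0+h,\qquad y=\rho^{3/2}w,$$
and
$$\Theta=|d\log\rho|^2+4\kappa .$$
Everything that follows depends on the fact that $\Theta$ is {\em real}.

\begin{lem}\label{reduced}
On $\OO$ we have
\begin{equation}\label{basic}
u_1+u_2=-h,\quad u_1\cdot u_2=w-\kappa,\quad\dv u_0=\kappa-w,\quad\Delta\rho=-6\kappa\rho,
\end{equation}
and
\begin{align}
d\log y&=-\tfrac32\sigma n,& d\sigma&=\sigma v+\tfrac12(3\sigma^2-1)n,\label{first}\\
\dv n&=6\sigma w-v\cdot n,& \dv v&=-\Theta-2w,\qquad n^2=\Theta-4w.\label{second}
\end{align}
\end{lem}
\begin{proof}
Since $e^{34}=\pm i\rho\,dt\wedge d\phi$, we have $d\omega_0=h\wedge\omega_0$, so \eqref{f1} gives $u_1+u_2=-h$.
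The $e^{34}$ component of \eqref{curv} for $i=0$ reads $-\alpha_1\wedge\alpha_2=(\kappa-w)e^{34}$, so \eqref{quat} gives $u_1\cdot u_2=w-\kappa$.
Hence $n^2=h^2-4u_1\cdot u_2=\Theta-4w$.

For a $1$-form $u$ on $\OO$, we have $\dv u=\dv_gu-h\cdot u$. Thus \eqref{f3} becomes
\begin{align*}
\dv u_0&=\kappa-w,\\
\dv u_1&=2(\kappa+\lambda_1)-u_0\cdot n+u_1^2,\\
\dv u_2&=2(\kappa+\lambda_2)+u_0\cdot n+u_2^2 .
\end{align*}
The difference of the last two equations is the formula for $\dv n$. Their sum is $\dv h=-6\kappa-h^2$, which yields the formulas for $\Delta\rho$ and $\dv v$.
Finally, \eqref{f2} gives
$$d\log w=-\tfrac32(h+\sigma n),\qquad d(\sigma w)=w\big(2\sigma u_0-\tfrac12n-\tfrac12\sigma h\big),$$
and these two equations are equivalent to \eqref{first}.
\end{proof}

Here is how this relates to LeBrun's method. The self-dual form $\omega=\omega_0/\rho$ is closed, and hence harmonic, although it is singular along the axis and the horizons.
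It has constant length for the metric $f^{-2}g$, where $f=\rho^{1/2}$. The quantity $fW^+(\omega,\omega)$ studied in \cite{leb19}, computed in this rescaled metric, is exactly $-2y$.
Moreover, \eqref{first} and \eqref{second} give
$$\Delta y=\big(\tfrac34n^2-9\sigma^2w\big)\,y ,$$
which is the contraction of the Weitzenb\"ock formula for $fW^+$ with $\omega\otimes\omega$. Closely related Riemannian identities appear in \cite{ls,chd}.
In our setting, the coefficients of this equation are complex, and it has no useful sign. The remedy is to use $y^{1/3}$ as a weight for
$\sigma^2-1$, which measures the failure of $\lambda_0$ to be a repeated eigenvalue. We therefore set
$$U=(\sigma^2-1)\,y^{1/3}.$$
Notice that $|U|$ and $d\log U$ do not depend on the choice of cube root.

\begin{prop}\label{key}
Wherever $w\neq0$ and $\sigma^2\neq0,1$, we have
\begin{equation}\label{main}
\Delta\log U+\frac{(d\log U)^2}{\sigma^2}=\frac{15}{4}\,\sigma^2\,\Theta .
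\end{equation}
\end{prop}
\begin{proof}
Set $\delta=\sigma^2-1$ and $\beta=4\sigma v+(5\sigma^2-1)n$. By \eqref{first},
$$d\log U=\frac{2\sigma\,d\sigma}{\delta}-\frac{\sigma n}{2}=\frac{\sigma}{2\delta}\,\beta .$$
Using \eqref{first} and \eqref{second}, and eliminating $w$ by means of $4w=\Theta-n^2$, we find that
\begin{align*}
\dv\beta&=-4\sigma(\Theta+2w)+(5\sigma^2-1)(6\sigma w-v\cdot n)+(4v+10\sigma n)\cdot d\sigma\\
&=\tfrac{15}{2}\sigma\delta\,\Theta+4\sigma v^2+(11\sigma^2-1)\,v\cdot n+\tfrac32\sigma(5\sigma^2-1)\,n^2\\
&=\tfrac{15}{2}\sigma\delta\,\Theta+\beta\cdot\big(v+\tfrac32\sigma n\big).
\end{align*}
Since $d(\sigma/\delta)=-(\sigma^2+1)\delta^{-2}d\sigma$, it follows that
$$\Delta\log U=\tfrac{15}{4}\sigma^2\Theta+\frac{1}{2\delta^2}\,\beta\cdot\Big[\sigma\delta\big(v+\tfrac32\sigma n\big)-(\sigma^2+1)\,d\sigma\Big].$$
By \eqref{first}, the bracket equals $-2\sigma v-\frac12(5\sigma^2-1)n=-\frac12\beta$. The last term is therefore
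$-\beta^2/4\delta^2=-\sigma^{-2}(d\log U)^2$.
\end{proof}

\section{The Maximum Principle}\label{maximum}

We now return to a stationary axisymmetric exterior. Write $\overline\Sigma$ for $\Sigma$ if $\kappa=1$, and for its compactification if $\kappa=-1$.
Since $\overline\Sigma$ is simply connected, its boundary components are spheres, and the action has two fixed points on each.
After capping off these spheres with balls, the classification of circle actions on $3$-manifolds \cite{ray} shows that there are no exceptional orbits,
and that $\overline\OO=\overline\Sigma/S^1$ is a disk with corners. Each boundary sphere contributes one edge and two corners, and the remaining edges come from the axis.

To use Proposition \ref{key}, we need to know where $\sigma^2$ lies in the complex plane.

\begin{lem}\label{half}
If \eqref{disc} holds on $\overline\Sigma$, then $w\neq0$ and $\re\sigma^2>\frac19$ on $\OO$. When $\kappa=-1$, we also have $x^{-3}w\neq0$ and $\re\sigma^2>\frac19$
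at the non-axis points at infinity.
\end{lem}
\begin{proof}
Inequality \eqref{disc} forces $\tr(W^+)^3=3\det W^+$ to be non-zero, so no eigenvalue vanishes. Since
$$\tr(W^+)^2=\tfrac32w^2(1+3\sigma^2),\qquad\tr(W^+)^3=\tfrac34w^3(9\sigma^2-1),$$
we have
$$1-\mathscr S=\frac{27\sigma^2(\sigma^2-1)^2}{(1+3\sigma^2)^3}.$$
If $\sigma^2=(1+is)/9$ with $s$ real, this gives
$$|1-\mathscr S|^2=\frac{(1+s^2)(64+s^2)^2}{(16+s^2)^3}=\frac{s^6+129s^4+4224s^2+4096}{s^6+48s^4+768s^2+4096}\geq1 .$$
Thus $\re\sigma^2$ never equals $\frac19$, and the same argument applies to $x^{-3}W^+$ at infinity. By connectedness, it now suffices to find a point where $\sigma^2$ is close to $1$.

At an interior point of the axis, $W^+$ commutes with the rotations generated by $\Phi$. It therefore has some eigenvalue $\lambda\neq0$ on the rotation-invariant line in
$\Lambda^+$, and equals $-\lambda/2$ on the orthogonal complement. Approach this point along a geodesic of $\Sigma$ normal to the axis.
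Then $\omega_0$ tends to a multiple of the self-dual part of $\nu\wedge e$, where $e$ lies in the plane of rotation and $\nu$ is orthogonal to that plane.
This form is orthogonal to the invariant line. Hence $w\to\lambda/2$ and $\sigma^2\to1$.
\end{proof}

The function $y$ was built to be conformally invariant, and so it has a finite limit at infinity when $\kappa=-1$. The next lemma supplies the boundary condition we need there.

\begin{lem}\label{infinity}
Suppose that $\kappa=-1$. Then $x^{-3}W^+$ is smooth up to $x=0$. Off the axis, each of the functions $x^{-3}w$, $y$, and $x^{-6}\tr(W^+)^2$ is real at $x=0$,
and has purely imaginary $x$-derivative there. Moreover, if $w_0$ is the boundary value of $x^{-3}w$, then
\begin{equation}\label{area}
x\,\partial_x\log\rho=-2-x^3w_0+O(x^4),
\end{equation}
uniformly up to the axis.
\end{lem}
\begin{proof}
In the Fefferman--Graham expansion \cite{fg} of $\gamma_x$, the coefficient of $x$ vanishes, those of $x^2$ and $x^4$ are determined by $\gamma_0$, and the
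coefficient $\gamma^{(3)}$ of $x^3$ is trace-free. Comparing with anti-de Sitter space, we obtain
$$\gamma_x=-\big(1+\tfrac{x^2}{4}\big)^2dt^2+\big(1-\tfrac{x^2}4\big)^2g_{S^2}+x^3\gamma^{(3)}+O(x^5).$$
Thus $A=\frac12\gamma_x^{-1}\partial_x\gamma_x$ is $O(x)$, and differs from its anti-de Sitter value by $\frac32x^2\gamma^{(3)}+O(x^4)$.

Identify $\Lambda^+$ with the complexified tangent bundle of the level sets of $x$, by wedging with their unit normal. Then $W^+=E+iB$, where the real endomorphisms
$E$ and $B$ are given by the Riccati and Codazzi equations:
$$E=-x^2\big(\partial_xA+A^2-x^{-1}A\big),\qquad B=\pm x^2\,\mathrm{curl}_{\gamma_x}A .$$
Both vanish for anti-de Sitter space. Consequently,
$$x^{-3}W^+=-\tfrac32\gamma^{(3)}+ixB_1+O(x^2)$$
for some real $B_1$.

The distribution orthogonal to the orbits is integrable, contains $\partial_x$, and contains $\partial_\theta$ at $x=0$. It is therefore spanned by $\partial_x$ and $\partial_\theta$.
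Hence $\omega_0$ corresponds to the real $\gamma_x$-unit vector $e=\partial_\theta/|\partial_\theta|$, and $w=-\gamma_x(W^+e,e)$.
Since $\partial_x\gamma_x=0$ at $x=0$, the claims about $x^{-3}w$, $x^{-6}\tr(W^+)^2$, and $y=(x^2\rho)^{3/2}x^{-3}w$ follow, with $w_0=\frac32\gamma^{(3)}(e,e)$. Finally,
$$\partial_x\log(x^2\rho)=\tr A-\gamma_x(Ae,e)=-\tfrac32x^2\gamma^{(3)}(e,e)+O(x^3),$$
which is \eqref{area}.
\end{proof}

We can now carry out the central step.

\begin{thm}\label{special}
Suppose that a stationary axisymmetric exterior satisfies \eqref{disc} on $\overline\Sigma$, and that $\Theta\geq0$. Then $\sigma^2\equiv1$.
\end{thm}
\begin{proof}
The eigenvalues of $W^+$ (or of $x^{-3}W^+$, when $\kappa=-1$) are bounded, and bounded away from zero, on the compact space $\overline\Sigma$.
Thus $\sigma$ is bounded, and $|U|$ is at most a constant times $\rho^{1/2}$ (respectively, $(x^2\rho)^{1/2}$). Hence $|U|$ extends continuously to $\overline\OO$, and
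vanishes on the axis and horizon edges.

Suppose that the maximum of $|U|$ is positive. Where $U\neq0$, write $d\log U=du+i\vartheta$, with $u=\log|U|$ and $\vartheta$ real. The real part of \eqref{main} is
\begin{equation}\label{sub}
\Delta u+\mathbf b\cdot du=\re(\sigma^{-2})\,|\vartheta|^2+\tfrac{15}4\,\Theta\,\re(\sigma^2),
\end{equation}
where $\mathbf b=\re(\sigma^{-2})\,du-2\im(\sigma^{-2})\,\vartheta$ is a smooth real $1$-form. The right-hand side is non-negative by Lemma \ref{half}.
If the maximum were attained in $\OO$, the strong maximum principle would make $|U|$ a positive constant, which is incompatible with its vanishing on the axis.

We must therefore have $\kappa=-1$, and the maximum is attained only at non-axis points at infinity. The sign of the left-hand side of \eqref{sub} is unchanged if we replace
$g_\OO$ with $x^2g_\OO$, and this metric, together with $u$ and $\mathbf b$, is smooth up to the boundary near such a point. Hopf's boundary lemma thus gives $\partial_xu<0$ there.
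But Lemma \ref{infinity} shows that $\sigma^2-1$ and $y$ are real at $x=0$, with imaginary $x$-derivatives. Hence
$$\partial_xu=\re\Big(\frac{\partial_x\sigma^2}{\sigma^2-1}+\frac{\partial_xy}{3y}\Big)=0 .$$
This contradiction proves that $U\equiv0$.
\end{proof}

\section{Some Type D Geometry}\label{typeD}

Throughout this section, we assume that \eqref{disc} holds on $\overline\Sigma$ and that $\sigma^2\equiv1$; thus, $g$ has Petrov type D.
The local theory of such metrics is classical \cite{car68,pd}. However, it allows for acceleration and NUT parameters, as well as for various degenerate cases,
so we will give a direct argument that makes use of our boundary conditions.

Label the eigenvalues so that $\sigma=1$. Then $\lambda_1=2w$ is simple, and since $\Sigma$ is simply connected, both $\omega_1$ and a cube root $Z=w^{-1/3}$
are smooth on all of $\Sigma$. Equation \eqref{first} now reduces to
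$$u_0=u_2=-d\log Z .$$
Substituting this into \eqref{f1} and \eqref{basic}, we find that
\begin{equation}\label{closed}
d(Z^{-2}\omega_1)=0,\qquad d(\rho^{-1}\omega_2)=0,
\end{equation}
and that
\begin{equation}\label{Z}
\Delta\log Z=Z^{-3}-\kappa,\qquad\Delta Z=h\cdot dZ .
\end{equation}

\begin{lem}\label{rect}
With the metric $|Z|^{-2}g_\OO$, the disk $\overline\OO$ is a Euclidean rectangle. It has coordinates $X,Y$ such that $e^2=|Z|\,dX$ and $e^1=|Z|\,dY$.
The axis consists of the two sides on which $Y$ is constant.
\end{lem}
\begin{proof}
We have $-\alpha_0=\langle\nabla e^1,e^2\rangle+\langle\nabla e^3,e^4\rangle$, where the first term is real and the second is imaginary. Since $\alpha_0=J_0\,d\log Z$,
the connection form of $g_\OO$ is $\langle\nabla e^1,e^2\rangle=-J_0\,d\log|Z|$. As $J_0e^1=-e^2$ and $J_0e^2=e^1$, the structure equations become
$de^a=d\log|Z|\wedge e^a$ for $a=1,2$. Thus $e^1/|Z|$ and $e^2/|Z|$ are closed, and $|Z|^{-2}g_\OO$ is flat.

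The axis and the horizons lie in zero sets of Killing fields. The corresponding edges are therefore geodesics of $g_\OO$ that meet at right angles,
and the invariant function $|Z|=|\frac16\tr(W^+)^2|^{-1/6}$ has zero normal derivative along them. When $\kappa=-1$, Lemma \ref{infinity} shows that
$|Z|^{-2}g_\OO=|x^{-3}w|^{2/3}x^2g_\OO$ is smooth up to the edge at infinity, and that this edge is also a geodesic orthogonal to the axis.
By Gauss--Bonnet, there are exactly four corners, so $\overline\OO$ is a rectangle.

Along a horizon, $W^+$ commutes with the boosts of the normal plane. Its simple eigenvector $\omega_1$ is thus boost-invariant, and so $\re\omega_1=e^{13}$ is,
up to sign, the area form of the horizon. Hence $X$ is constant on a horizon edge, and the claim follows.
\end{proof}

We next use the regularity of a horizon to eliminate the unwanted parameters. The computation on the horizon itself is the same as in
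the ``local no-hair theorem'' of \cite{dlp}.

\begin{lem}\label{split}
For a suitable choice of cube root, $Z=r(X)+ip(Y)$, where $r$ and $p$ are real, $p$ vanishes somewhere, and $r$ vanishes nowhere.
\end{lem}
\begin{proof}
In a type D vacuum spacetime, $Z\omega_1$ is a Killing spinor, and its divergence is a complex Killing field \cite{wp,hs}. Up to a constant factor, this is the
field $\xi$ dual to $\xi^\flat=J_1dZ$. It is invariant and tangent to the orbits, so the Killing equation forces it to be a constant combination of $T$ and $\Phi$.
Choose a horizon $H$, let $K=T-\Omega_H\Phi$ be the Killing field that vanishes on $H$, and write $\xi=c_1\Phi+c_2K$, with $c_1,c_2\in\mathbb C$.

The metric of $H$ takes the form $\ell^2(G^{-1}d\mu^2+G\,d\phi^2)$, where $\ell$ is constant, $\mu\in[-1,1]$, and $G(\mu)$ satisfies $G(\pm1)=0$ and $G'(\pm1)=\mp2$.
Along $H$, the equation $dZ=-J_1\xi^\flat$ shows that $Z=Z_0+c\mu$, where $c=\pm\ell^2c_1$. Since $H$ is totally geodesic, its Gauss curvature is
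$$-G''/2\ell^2=\kappa+2\re w,$$
and the curvature of its normal bundle is a constant multiple of $\im w$ times the area form. The normal bundle is trivial, and $\int\mu\,G''d\mu=0$. Therefore
$$\int_{-1}^1w\,d\mu=\frac{2Z_0}{(Z_0^2-c^2)^2}\in\RR,\qquad\int_{-1}^1\mu\,w\,d\mu=\frac{-2c}{(Z_0^2-c^2)^2}\in i\RR .$$
As $Z_0\neq0$, it follows that $c/Z_0$ is imaginary, and then that $Z_0^3$ is real. Choose the cube root so that $Z_0$ is real. Then $c_1$ is imaginary,
and $Z$ takes complex conjugate values at the two poles of $H$.

Since $\xi^\flat\wedge\omega_1=-\star dZ$, equations \eqref{closed} and \eqref{Z} give
$$d\xi^\flat\wedge\omega_1=\big(-\Delta Z-h\cdot dZ+2Z^{-1}(dZ)^2\big)\,e^{1234}=2(\kappa Z-Z^{-2})\,e^{1234}.$$
At the two poles, $d\Phi^\flat=\pm2e^{13}$, with opposite signs. On the other hand, $dK^\flat=2ik\,e^{42}$ along $H$, where the surface gravity $k$ is a non-zero real constant.
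Evaluating the last display at the two poles and adding, we see that $ikc_2$ is real. Thus $c_2$ is also imaginary, and $\xi$ is $i$ times a real vector field.

Now $J_1$ takes the real form $e^3$ to $\pm e^1$, and the imaginary form $e^4$ to $\pm e^2$. Hence $dZ=-J_1\xi^\flat$ is an imaginary multiple of $dY$ plus a real multiple of $dX$,
and $Z=r(X)+ip(Y)$. Finally, $p$ vanishes where $\mu=0$, and $Z$ is nowhere zero, so $r$ is nowhere zero.
\end{proof}

What remains is an exercise in separation of variables.

\begin{thm}\label{identify}
A stationary axisymmetric exterior that satisfies \eqref{disc} on $\overline\Sigma$, and has $\sigma^2\equiv1$, is a Kerr--de Sitter, Nariai, or Kerr--anti-de Sitter exterior.
\end{thm}
\begin{proof}
Since $g_\OO=|Z|^2(dX^2+dY^2)$, the imaginary and real parts of the first equation in \eqref{Z} are
\begin{align*}
p\,(r''+1+2\kappa r^3)+r\,(p''+2\kappa p^3)&=0,\\
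rr''-r'^2-r+\kappa r^4&=pp''-p'^2+\kappa p^4 .
\end{align*}
It follows that there are constants $\epsilon$ and $k_0$ such that
\begin{equation}\label{ode}
\begin{aligned}
r'^2&=Q(r):=k_0-2r+\epsilon r^2-\kappa r^4,&\qquad r''&=\tfrac12Q'(r),\\
p'^2&=P(p):=k_0-\epsilon p^2-\kappa p^4,& p''&=\tfrac12P'(p).
\end{aligned}
\end{equation}
Indeed, if $p\not\equiv0$, both equations separate. If $p\equiv0$, the second says that $(r'^2+2r+\kappa r^4)/r^2$ is a constant $\epsilon$, and \eqref{ode} holds with $k_0=0$.

If $Z$ is constant, then $u_0=u_2=0$, and $\omega_1$ is parallel. The metric is then locally a product of two surfaces of curvature $3\kappa$, where $\kappa=Z^{-3}$.
One of them is a sphere, so $\kappa=1$ and we have the non-rotating Nariai exterior. Assume henceforth that $Z$ is not constant.

The second equation in \eqref{Z} says that $r''=r'\,\partial_X\log\rho$ and $p''=p'\,\partial_Y\log\rho$. Hence $\rho$ is a constant multiple of a product $f_1(X)f_2(Y)$,
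where we may take $f_1=r'$ if $r$ is non-constant, and $f_2=p'$ if $p\not\equiv0$. In all cases, $\Delta\rho=-6\kappa\rho$ and \eqref{ode} then give
$$f_1''=(\epsilon-6\kappa r^2)f_1,\qquad f_2''=-(\epsilon+6\kappa p^2)f_2 .$$
The real and imaginary parts $e^{23}/\rho$ and $e^{14}/\rho$ of $\omega_2/\rho$ are closed by \eqref{closed}. Therefore
$$e^3=\frac{f_2\,\zeta(X)}{|Z|},\qquad e^4=\frac{if_1\,\eta(Y)}{|Z|},$$
where $\zeta$ and $\eta$ take values in the real span of $dt$ and $d\phi$. The remaining equation $d(Z^{-2}\omega_1)=0$ becomes
$f_2\,\partial_X(Z^{-2}\zeta)+if_1\,\partial_Y(Z^{-2}\eta)=0$, or equivalently
\begin{equation}\label{vert}
f_2\,p\,\zeta'+f_1\,r\,\eta'=0,\qquad f_2\,(r\zeta'-2r'\zeta)=f_1\,(p\eta'-2p'\eta).
\end{equation}
Below, $\tau$, $\psi$, and $\chi$ denote constant linear combinations of $t$ and $\phi$.

If $p\equiv0$, then \eqref{vert} gives $\eta=d\tau$ and $\zeta=r^2d\psi$, so that
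$$g=\frac{r^2dr^2}{Q}-\frac{Q}{r^2}\,d\tau^2+r^2(dY^2+f_2^2\,d\psi^2),\qquad f_2''=-\epsilon f_2 .$$
Since $f_2$ vanishes at both ends of the $Y$-interval, $\epsilon>0$, and $g$ has the Schwarzschild--(anti-)de Sitter form.

If $p\not\equiv0$, the first equation in \eqref{vert} gives $\eta=d\tau-p^2d\psi$ and $\zeta'=2rf_1\,d\psi$. The second then reads
$$r'\zeta=f_1\,(d\tau+r^2d\psi).$$
When $r$ is non-constant, we obtain $\zeta=d\tau+r^2d\psi$, and $g$ has the form \eqref{kerr}. When $r$ is constant, it is a double zero of $Q$, and we obtain
$$g=(r^2+p^2)\Big(dX^2-f_1^2\,d\psi^2+\frac{dp^2}{P}\Big)+\frac{P}{r^2+p^2}\,(d\chi+2rF\,d\psi)^2,$$
where $F'=f_1$ and $f_1''=\frac12Q''(r)f_1$. This is the form of the rotating Nariai metric.

It remains to check the ranges of the parameters. If $p\not\equiv0$, then $p$ passes through $0$ while running between consecutive simple zeros $\pm a$ of the even polynomial $P$. Hence
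$$P=(a^2-p^2)(b+\kappa p^2),\qquad Q=(r^2+a^2)(b-\kappa r^2)-2r,$$
where $b>0$ and $b+\kappa a^2>0$. If $p\equiv0$, the same formula for $Q$ holds with $a=0$ and $b=\epsilon$.
When $\kappa=1$, Descartes' rule shows that $Q$ has at most one negative zero, counted with multiplicity. Since $r$ never vanishes, it is therefore positive.
It either runs between two consecutive simple zeros of $Q$, or else equals a double zero; in the latter case $Q''(r)<0$, because $f_1$ vanishes at both horizons.
When $\kappa=-1$, the polynomial $Q$ has no negative zeros, and $|Z|\to\infty$ at infinity. Thus $r$ runs from a simple positive zero of $Q$ to $+\infty$.

Dividing $r$, $p$, and $a$ by $\sqrt b$ now puts $Q$ and $P$ into the form used in \eqref{kerr}, with subextremal parameters and $m=b^{-3/2}$.
Finally, $\Phi$ is determined up to sign by the requirement that it vanish on the axis and generate a smooth rotation of period $2\pi$, so the angular identification is the standard one.
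\end{proof}

\section{The Main Theorems}\label{proofs}

The results announced in the introduction now follow quickly.

\medskip
\noindent{\sf Proof of Theorem \ref{A}.}
When $\kappa=1$, the inequality $\Theta>0$ is automatic. Thus \eqref{disc} implies that $\sigma^2\equiv1$ by Theorem \ref{special}, and Theorem \ref{identify} identifies the metric.
Conversely, for a Kerr--de Sitter or Nariai exterior, $W^+$ has eigenvalues $(2w,-w,-w)$ with $w=m(r\pm ip)^{-3}\neq0$, so that \eqref{disc} holds. \hfill$\Box$

\medskip
\noindent{\sf Proof of Theorem \ref{B}.}
The assumption $|d\log\rho|\geq2$ says that $\Theta\geq0$, so Theorems \ref{special} and \ref{identify} again apply.

Conversely, a Kerr--anti-de Sitter exterior has $\mathscr S\equiv1$, and $x^{-3}w$ is non-zero on $\overline\Sigma$, with positive boundary value $w_0=\lim m/(xr)^3$.
Since $\rho$ is a constant multiple of $\sqrt{PQ}$, we also have
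$$(r^2+p^2)\,\Theta=\frac{N(r)}{Q}+\frac{(1-a^2)^2p^2}{P},$$
where the last term is to be read as $\cot^2\theta$ when $a=0$, and where
$$N=\tfrac14Q'^2-4r^2Q=4mr^3+(1-a^2)^2r^2-2m(1+a^2)r+m^2 .$$
This cubic is convex for $r>0$. It satisfies $N(r_+)=\frac14Q'(r_+)^2>0$ and $N'(r_+)=(2r_+^2+1+a^2)\,Q'(r_+)>0$. Hence $N>0$ for $r\geq r_+$, and $\Theta>0$ on $\OO$. \hfill$\Box$

\medskip
\noindent{\sf Proof of Theorem \ref{C}.}
The second fundamental form of $\Sigma$ is $\pm\frac1{2V}\mathcal L_{\Omega\Phi}\,g_\Sigma$, and $V$ vanishes simply along the horizons. By the Gauss and Codazzi equations,
$W^+$ therefore depends continuously on the data $(g_\Sigma,V,\Omega)$, uniformly on $\Sigma$. When $\kappa=-1$, the same is true of $x^{-3}W^+$ on $\overline\Sigma$.

We first prove openness. Inequality \eqref{disc} is an open condition on the compact space $\overline\Sigma$, so the case $\kappa=1$ follows from Theorem \ref{A}.
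When $\kappa=-1$, we must also show that $|d\log\rho|\geq2$ for all exteriors near a given Kerr--anti-de Sitter exterior. These have $w_0$ bounded below by a positive constant,
and the error term in \eqref{area} is uniformly controlled. Hence $|d\log\rho|\geq|x\,\partial_x\log\rho|>2$ on a fixed collar of infinity.
Outside this collar, the given exterior has $|d\log\rho|>2$, and $|d\log\rho|\to\infty$ at the axis and the horizon. Its $|d\log\rho|$ is thus bounded below there by a constant greater than $2$.
Since the ratio of the nearby function $\rho$ to the given one is $C^1$-close to $1$, the inequality persists. Theorem \ref{B} now applies.

To prove closedness, consider a convergent sequence of exteriors from the relevant family. The identity $[\tr(W^+)^2]^3=6[\tr(W^+)^3]^2$ and the inequality $\Theta\geq0$
pass to the limit. By Theorems \ref{A} and \ref{B}, it thus suffices to find a uniform positive lower bound for $|w|$ when $\kappa=1$, and for $x^{-3}|w|$ when $\kappa=-1$.
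Along the sequence, the area
$$\frac{4\pi(r_+^2+a^2)}{1+\kappa a^2}$$
of the horizon $r=r_+$ is bounded, and bounded away from zero. In addition,
$$2m=\frac{(r_+^2+a^2)(1-\kappa r_+^2)}{r_+},\qquad r_+^2(1-3\kappa r_+^2)-a^2(1+\kappa r_+^2)=r_+Q'(r_+)\geq0 .$$
These formulas also hold for the Nariai exteriors, where $r\equiv r_+$.

If $\kappa=1$, it follows that $a^2\leq r_+^2\leq\frac13$. Hence $r_+$, and therefore $m\geq r_+/3$, is bounded away from zero.
Since $r<1$ on the exterior, $|w|=m(r^2+p^2)^{-3/2}$ is also bounded away from zero.

If $\kappa=-1$, the same inequality together with $a^2<1$ gives $a^2\leq3r_+^2$. Hence $r_+$ is bounded and bounded away from zero, and $m\geq r_+/2$.
Moreover, $|dr|^2\leq Q/r^2\leq r^2+5$. Thus $r\leq Ce^{d}$, where $d$ is the distance in $\Sigma$ from the horizon. Since the compactified metrics converge, we also have
$d\leq C-\log x$, with $C$ independent of the term in the sequence. Therefore $x^2(r^2+p^2)$ is uniformly bounded, and $x^{-3}|w|$ is bounded away from zero. \hfill$\Box$

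\bigskip

It is natural to ask whether the strict inequality in \eqref{disc} could be relaxed. For a static exterior, $W^+$ is represented along $\Sigma$ by a real symmetric matrix,
so $0\leq\mathscr S\leq1$ wherever $W^+\neq0$, and the weak form of \eqref{disc} holds automatically. However, static axisymmetric solutions with $\Lambda>0$ and several black holes have been
found numerically \cite{dgsw}, and have also been constructed rigorously \cite{many}. Theorem \ref{A} therefore becomes false if ``$<$'' is replaced with ``$\leq$''.

The point at which our argument then breaks down is easy to locate. In the static case $\sigma^2$ is real and non-negative, but it may vanish, and at such a point
equation \eqref{main} degenerates and no longer prevents $|U|$ from having a maximum. More generally, the proof of Theorem \ref{special} uses \eqref{disc} only to keep the eigenvalues away from
zero and $\sigma^2$ in the right half-plane. An analogue of Robinson's theorem for $\Lambda>0$ would thus follow if one could show that these two properties are forced by
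having just one black hole. We do not know whether this is the case.

\noindent{\sc Keywords:} Einstein metric, Weyl curvature, harmonic form, black hole, no-hair theorem, Kerr--de Sitter, Kerr--anti-de Sitter.

\medskip
\noindent{\sc MSC classification:} 83C57 (Primary), 53C25, 53C50, 83C20.

\end{document}
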